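# The Amit–Gutfreund–Sompolinsky solution of the Hopfield model is exact up to the de Almeida–Thouless line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Hopfield model with $\alpha N$ binary patterns, at any load and any positive temperature. We prove that the replica symmetric formula of Amit, Gutfreund and Sompolinsky is exact if and only if the de Almeida–Thouless condition holds. This applies to the total free energy and to the free energy at a prescribed overlap with one pattern. We deduce that every stable replica symmetric retrieval solution describes a metastable state. In particular, at temperature $1/30$ the network stores $0.138N$ patterns as metastable states with overlap above $0.967$.

## 1. Introduction

### 1.1 The model and the prediction

Let $\xi^1,\dots,\xi^M$ be independent and uniform in $\{\pm1\}^N$, with $M/N\to\alpha\in(0,\infty)$, and let $\beta>0$. Put $m_\mu(\sigma)=\xi^\mu\cdot\sigma/N$. For $\Sigma\subset\{\pm1\}^N$, let
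$$Z(\Sigma)=\sum_{\sigma\in\Sigma}\exp\Big(\frac{\beta N}2\sum_{\mu\le M}m_\mu(\sigma)^2\Big),\qquad F_N=\frac1N\mathbb E\log Z(\{\pm1\}^N).$$
The configurations that recall only the first pattern, with overlap near $m$, form the set
$$B(m,\varepsilon)=\{\sigma:\ |m_1(\sigma)-m|\le\varepsilon,\ \max_{\mu\ge2}|m_\mu(\sigma)|\le\varepsilon\}.$$

Throughout, $z,z'$ are independent standard Gaussians. Define
$$D(q)=1-\beta(1-q),\qquad \mathcal Q=\{q\in[0,1):D(q)>0\},\qquad K(q)=\frac12\Big(\frac{\beta q}{D(q)}-\log D(q)\Big).$$
The replica symmetric landscape of Amit, Gutfreund and Sompolinsky (AGS) [1] is the function $f$ on $[0,1]$ given by
$$\begin{aligned}
\Lambda(m,v)&=\inf_{h\in\mathbb R}\{\mathbb E\log2\cosh(h+\sqrt v z)-hm\},\\
\bar f(m,q)&=\frac{\beta m^2}2+\alpha K(q)+\sup_{v\ge0}\Big\{\Lambda(m,v)-\frac{v(1-q)}2\Big\},\\
f(m)&=\inf_{q\in\mathcal Q}\bar f(m,q).
\end{aligned}\tag{1}$$
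For $m<1$ the optimizers $(h,v,q)$ are unique (Lemma 6) and satisfy
$$m=\mathbb E\tanh(h+\sqrt vz),\quad q=\mathbb E\tanh^2(h+\sqrt vz),\quad v=b^2q,\quad\text{where } b=\frac{\beta\sqrt\alpha}{D(q)}.\tag{2}$$
At a critical point of $f$ one has $h=\beta m$, and (2) becomes the AGS system of equations. The de Almeida–Thouless (AT) parameter is
$$\mathrm{AT}(m)=b^2\,\mathbb E\operatorname{sech}^4(h+\sqrt vz).$$
AGS predicted that their solution is exact when $\mathrm{AT}\le1$, and that retrieval states exist up to $\alpha\approx0.138$. The reentrance of their retrieval line below temperature $0.023$ was studied numerically in [2].

### 1.2 Previous results

*Replica symmetry.* Talagrand [3] proved the AGS formula for $\beta(1+\sqrt\alpha)<1$. In the retrieval phase, the results of Bovier and Gayrard [4] and of Talagrand [3, 5] require $\alpha$ to be sufficiently small, depending on $\beta$.

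*The free energy.* Ali, Boursier, Chen, Ho, Issa and Mourrat [6] recently identified $\lim F_N$ as a variational problem over probability measures. They leave the replica symmetric region open. For small $\alpha$ they conjecture that it ends, at low temperature, at $\beta=(1+o(1))\beta_*(\alpha)$, where
$$\beta_*(\alpha)=\frac{3\sqrt{2\pi}}{4\sqrt\alpha}\,e^{1/(2\alpha)}.$$
For Gaussian patterns, which have no retrieval phase, Camilli, Contucci and Mingione [7] announced a variational formula and symmetry breaking for $\beta(1+\sqrt\alpha)>1$.

*Capacity.* At zero temperature, Newman [8] proved that patterns are stored with a small fraction of errors up to $\alpha\approx0.056$. Feng, Shcherbina and Tirozzi [9] reached $0.113$. Stojnic [10] obtained zero-temperature values near $0.138$ by numerically evaluating the first levels of a random duality hierarchy. These results concern the energy. Ours concern the free energy at positive temperature, which is the setting of the AGS phase diagram.

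### 1.3 New results

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-k})$ for every $k$.

**Theorem 1 (the AT line is exact).** Let $\alpha,\beta>0$ and $m\in[0,1)$.

(a) If $\mathrm{AT}(m)\le1$, then for every $\eta>0$ and all small $\varepsilon>0$, w.o.p. $|N^{-1}\log Z(B(m,\varepsilon))-f(m)|\le\eta$.

(b) If $\mathrm{AT}(m)>1$, there are $\eta,\varepsilon>0$ such that w.o.p. $N^{-1}\log Z(B(m,\varepsilon))\le f(m)-\eta$.

**Theorem 2 (free energy).** If some maximizer $m$ of $f$ has $\mathrm{AT}(m)\le1$, then $F_N\to\max f$. Otherwise $\limsup F_N<\max f$.

**Theorem 3 (retrieval states).** Let $m^*\in(0,1)$ be a local maximum of $f$ with $\mathrm{AT}(m^*)\le1$. There is $\varepsilon>0$ such that for each $\varepsilon'\in(0,\varepsilon)$ and some $c>0$, w.o.p.
$$Z\big(B(m^*,\varepsilon)\setminus B(m^*,\varepsilon')\big)\le e^{-cN}Z\big(B(m^*,\varepsilon')\big),$$
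and the right side is positive.

By a union bound, this holds around all $M$ patterns simultaneously.

Theorem 3 also implies metastability. Start Glauber dynamics from the Gibbs measure conditioned on $B(m^*,\varepsilon')$. By stationarity of the Gibbs measure, the chain lies in $B(m^*,\varepsilon)\setminus B(m^*,\varepsilon')$ at any given step with probability at most $e^{-cN}$. It therefore stays in $B(m^*,\varepsilon)$ for $e^{cN/2}$ steps with probability at least $1-e^{-cN/2}$.

**Corollary 4 (capacity $0.138$).** For $\beta=30$ and every $\alpha\in(0,0.138]$, Theorem 3 applies at some $m^*>0.967$.

**Corollary 5 (the low-temperature threshold conjectured in [6]).** Fix $\eta\in(0,1)$ and let $\alpha$ be sufficiently small. Then $F_N\to\max f$ for $2\le\beta\le(1-\eta)\beta_*(\alpha)$, while $\limsup F_N<\max f$ for $\beta\ge(1+\eta)\beta_*(\alpha)$.

We do not prove an upper bound on the capacity, since we do not exclude retrieval states with broken replica symmetry.

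### 1.4 Method

Our lower bound resembles Kim's proof that the AT surface is exact for positive semidefinite multi-species Sherrington–Kirkpatrick (SK) models with centered Gaussian field [11]. Kim deforms the model along a path that preserves both the replica symmetric fixed point and the spectral AT condition. The error is then a quadratic form in the deviation of the overlaps from that fixed point.

The Hopfield model is a two-species model, with Ising spins and Gaussian hidden units. Its variance matrix is indefinite, so along Kim's path the error has no sign. Our path has both invariants but a different endpoint, joining
$$\Delta_1=\begin{pmatrix}0&\beta\\ \beta&0\end{pmatrix}\qquad\text{to}\qquad\Delta_0=\begin{pmatrix}b^2&0\\0&\beta^2/b^2\end{pmatrix}.$$
The matrix $\Delta_0-\Delta_1$ is positive semidefinite and annihilates the fixed point $(q,v/\beta)$. The analogue of Kim's stability matrix is $\Gamma=\operatorname{diag}(\mathbb E\operatorname{sech}^4(h+\sqrt vz),\ \alpha/D(q)^2)$. The spectral radius of $\Gamma\Delta_1$ is $\sqrt{\mathrm{AT}}$, and $\Gamma\Delta_0=\operatorname{diag}(\mathrm{AT},1)$. Thus the decoupled endpoint is stable exactly when the Hopfield model is. This gives a lower bound that is sharp in the whole AT region.

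Related decouplings appear in [12, 13]. Our upper bound is a one-step version of Mourrat's bound [14] and uses his contact point argument. We prove it directly, without ultrametricity. The separation of finitely many condensed patterns, and the use of concavity in the squared field, appear in [6]. The instability argument follows Toninelli [15].

Besides standard inequalities, we use two known facts. Write $R=\sigma^1\cdot\sigma^2/N$.

**(SK)** Let $H$ be a centered Gaussian field on $\{\pm1\}^N$ with covariance $Nb^2R^2/2$. For all $h\in\mathbb R$ and $q\in[0,1]$,
$$\lim\frac1N\mathbb E\log\sum_\sigma e^{H(\sigma)+h\sum_i\sigma_i}\le\mathbb E\log2\cosh(h+b\sqrt qz)+\frac{b^2(1-q)^2}4$$
(Guerra [16]). Equality holds if $h=q=0$ and $b\le1$ [17]. Equality also holds if $h>0$, $q=\mathbb E\tanh^2(h+b\sqrt qz)$ and $b^2\mathbb E\operatorname{sech}^4(h+b\sqrt qz)\le1$ (Lopatto [18, Theorem 1.1]).

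**(Sph)** Let $H$ be a centered Gaussian field on the unit sphere of $\mathbb R^n$ with covariance $n\kappa^2(x^1\cdot x^2)^2/2$, where $\kappa\ge1$. For the uniform probability measure, $n^{-1}\mathbb E\log\int e^H\to\kappa-\frac34-\frac12\log\kappa$ [19].

## 2. Preliminaries

For $m\in[0,1)$, let $h_m(v)\ge0$ be the solution of $\mathbb E\tanh(h+\sqrt vz)=m$. It is the minimizer in $\Lambda(m,v)$. Put
$$q_m(v)=\mathbb E\tanh^2(h_m(v)+\sqrt vz),\qquad \alpha_m(v)=\frac{v\,D(q_m(v))_+^2}{\beta^2q_m(v)}.$$

**Lemma 6.** Let $m\in[0,1)$.

(i) For $v>0$ we have $h_m'\ge0$, $q_m'>0$ and $(q_m(v)/v)'<0$. Hence $\alpha_m$ is nondecreasing, and $\alpha_m'>0$ wherever $\alpha_m>0$.

(ii) The optimizers in (1) are unique and satisfy (2). If $m>0$, then $v$ is the unique solution of $\alpha_m(v)=\alpha$. If $\mathrm{AT}(m)\le1$, then either $h>0$, or $h=v=q=0$ and $b\le1$.

(iii) The function $f$ is analytic on $(0,1)$, with $f'(m)=\beta m-h$, and $f'(m)\to-\infty$ as $m\to1$. It attains its maximum on $[0,1]$, and $f(1)=\beta(1+\alpha)/2<\max f$.

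*Proof.* (i) Write $X=h_m(v)+\sqrt vz$, $T=\tanh X$ and $S=\operatorname{sech}^2X$. Let $\hat{\mathbb E}$ be the expectation weighted by $S/\mathbb ES$. Since $h_m\ge0$, an odd function of $X$ that is nonnegative on $[0,\infty)$ has nonnegative mean. Differentiation gives $h_m'=\hat{\mathbb E}T\ge0$ and
$$q_m'=\mathbb E[S^2-2T^2S]+2\,\mathbb E[TS]\,\hat{\mathbb E}T=\mathbb E[S]\,\big(\hat{\mathbb E}S-2\widehat{\operatorname{Var}}\,T\big).$$
Under $\hat{\mathbb E}$, the negative log-density of $X$ has second derivative $2S+1/v$. The Brascamp–Lieb inequality gives
$$\widehat{\operatorname{Var}}\,T\le\hat{\mathbb E}\frac{S^2}{2S+1/v}<\frac12\hat{\mathbb E}S,$$
so $q_m'>0$. (This is a scalar case of the convexity in [20].) Gaussian integration by parts also gives
$$vq_m'=\mathbb E[XTS]-\mathbb E[TS]\,\hat{\mathbb E}X<\mathbb ET^2=q_m,$$
where we used $x\operatorname{sech}^2x<\tanh x$ for $x>0$.

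(ii) We have $\partial_v\Lambda=(1-q_m)/2$, $q_m(0)=m^2$ and $1-q_m(v)\le\sqrt{2/(\pi v)}$. So the supremum in $\bar f(m,q)$ has a unique maximizer $v(q)$. It equals $q_m^{-1}(q)$ if $q>m^2$, and $0$ otherwise. Since $K'(q)=-\beta^2q/(2D(q)^2)$,
$$2\partial_q\bar f=v(q)-\alpha\beta^2q/D(q)^2.$$
This is negative for $0<q\le m^2$, and it has the sign of $\alpha_m(v(q))-\alpha$ for $q>m^2$. It is positive near $q=1$. It is negative just to the right of $\inf\mathcal Q$, except possibly when $m=0$ and $\beta<1$.

By (i), the minimizer is therefore the unique positive zero of the derivative, or else $m=q=v=h=0$. In both cases (2) holds. If $m>0$ then $h>0$. If $m=0$ and $v>0$, the strict Gaussian Poincaré inequality gives $q<v\,\mathbb ES^2$, that is, $\mathrm{AT}(0)>1$.

(iii) Analyticity follows from the implicit function theorem, and the formula for $f'$ from stationarity. Also $h\ge h_m(0)=\operatorname{artanh}m$.

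Since $\Lambda(m,v)\le\Lambda(m,0)+\sqrt v$, the supremum over $v$ may be restricted to a compact set depending only on $q$. Hence $\bar f(\cdot,q)$ and $f$ are upper semicontinuous, and $f$ attains its maximum.

Finally, $\Lambda(1,v)=0$ and $\inf K=\beta/2$, which gives $f(1)$. Taking $v=0$ gives
$$f(m)\ge\beta m^2/2+\Lambda(m,0)+\alpha\beta/2.\tag{3}$$
The entropy $\Lambda(m,0)$ has infinite slope at $m=1$, so $f(m)>f(1)$ for $m$ close to $1$. ∎

Let $\gamma_n$ be the standard Gaussian measure on $\mathbb R^n$. For an $n\times N$ matrix $J$, a nonempty $\Sigma\subset\{\pm1\}^N$ and $Y\subset\mathbb R^n$, put
$$Z_J(\Sigma,Y)=\sum_{\sigma\in\Sigma}\int_Ye^{\sqrt{\beta/N}\,y\cdot J\sigma}\,\gamma_n(dy).$$
Let $Y_L=\{|y|^2\le LN\}$ and $Y_{L,\delta}=Y_L\cap\{|y|_\infty\le\delta\sqrt N\}$. We write $G$ for a matrix of independent standard Gaussians and $\Xi$ for a matrix of independent uniform signs.

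**Lemma 7.** For $\delta\le1$ and $C=C(\beta,L)$,
$$|\mathbb E\log Z_\Xi(\Sigma,Y_{L,\delta})-\mathbb E\log Z_G(\Sigma,Y_{L,\delta})|\le C\delta N.$$
For $J\in\{G,\Xi\}$ and $Y\in\{Y_L,Y_{L,\delta}\}$, the variable $\log Z_J(\Sigma,Y)$ deviates from its mean by more than $\eta N$ with probability at most $Ce^{-\eta^2N/C}$.

*Proof.* The map $J\mapsto\log Z_J$ is convex and $\sqrt{\beta LN}$-Lipschitz. Gaussian concentration and Talagrand's convex concentration inequality give the second claim.

For the first, differentiate the expectation along $J_t=\sqrt t\,\Xi+\sqrt{1-t}\,G$. Regard the Gibbs average $\langle y_\mu\sigma_i\rangle$ as a function $F$ of the entry $\Xi_{\mu i}$. For a uniform sign $e$,
$$|\mathbb E\,eF(e)-\mathbb EF'(e)|\le2\sup_{[-1,1]}|F''|.$$
The terms $F'$ cancel against those from Gaussian integration by parts. Moving one entry within $[-1,1]$ changes the exponent by at most $2\sqrt\beta\,\delta$, so $\sup|F''|\le CtN^{-1}\langle|y_\mu|^3\rangle$. The derivative in $t$ is thus bounded in absolute value by $CN^{-3/2}\sum_{\mu,i}\mathbb E\langle|y_\mu|^3\rangle\le C\delta LN$. ∎

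## 3. The lower bound

**Proposition 8.** If $m\in[0,1)$ and $\mathrm{AT}(m)\le1$, then for all $\varepsilon,\eta>0$, w.o.p. $N^{-1}\log Z(B(m,\varepsilon))\ge f(m)-\eta$.

*Proof.* We may take $\varepsilon$ as small as we wish. By a change of signs we may assume $\xi^1=(1,\dots,1)$. Put $\Sigma=\{|m_1-m|\le\varepsilon\}$ and $n=M-1$. Take $h,v,q,b$ from (2), and write $D=D(q)$.

*Step 1: the Ising endpoint.* Let $H^{\rm I}$ be the field in (SK), and let $P(h')$ be the right side of (SK) at $(h',q)$. By Lemma 6(ii), equality holds in (SK) at $h'=h$. Also $P'(h)=m$ and $P''\le1$.

Apply the bound in (SK) at $h\pm\varepsilon$, together with Gaussian concentration. With probability tending to one, the contribution of $\Sigma^c$ to the partition function at field $h$ is at most
$$\sum_\pm e^{N(P(h\pm\varepsilon)\mp\varepsilon m-\varepsilon^2+o(1))}\le e^{N(P(h)-\varepsilon^2/2+o(1))}.$$
This is negligible, so
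$$\frac1N\mathbb E\log\sum_{\sigma\in\Sigma}e^{H^{\rm I}(\sigma)}\ge\Lambda(m,v)+\frac{b^2(1-q)^2}4-h\varepsilon-o(1).$$

*Step 2: the interpolation.* Put $\kappa=1+\beta q/D$ and $\rho=\alpha\kappa/D$. Give the sphere $|y|^2=\rho N$ in $\mathbb R^n$ its uniform probability measure, and write $Q=y^1\cdot y^2/N$. Let $H^{\rm S}$ be an independent centered Gaussian field on this sphere with covariance
$$\frac{N\beta^2Q^2}{2b^2}=\frac{\alpha N\kappa^2(Q/\rho)^2}{2}.$$
By (Sph), its free energy divided by $N$ tends to $\alpha(\kappa-\frac34-\frac12\log\kappa)$.

The covariance of $H^{\rm I}(\sigma)+H^{\rm S}(y)$ exceeds that of $\sqrt{\beta/N}\,y\cdot G\sigma$ by $\frac N2(bR-\beta Q/b)^2$. Along the Gaussian interpolation from the first field to the second, the free energy divided by $N$ therefore has derivative
$$\tfrac14\,\mathbb E\langle(bR-\beta Q/b)^2\rangle-\tfrac14(b-\beta\rho/b)^2\ \ge\ -\frac{b^2}4+\frac{\beta\rho}2-\frac{\alpha\kappa^2}4.$$

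Fix $L>\rho$. The spherical average of $e^{y\cdot u}$ increases with the radius. By Cramér's theorem,
$$\liminf\frac1N\log\gamma_n(\rho N\le|y|^2\le LN)\ge\frac\alpha2\Big(1+\log\frac\kappa D-\frac\kappa D\Big).$$
Add these contributions and use $(\beta-1)/D=\kappa-2$. We obtain
$$\begin{aligned}
\liminf\frac1N\mathbb E\log Z_G(\Sigma,Y_L)+h\varepsilon
&\ge\Lambda(m,v)-\frac v2+\frac{vq}4+\alpha\Big(\frac{\kappa^2-1}4-\frac12\log D\Big)\\
&=f(m)-\frac{\beta m^2}2.
\end{aligned}\tag{4}$$
The last equality uses $\alpha(\kappa-1)^2=b^2q^2=vq$.

*Step 3: binary patterns.* Under the disorder-averaged Gibbs measure of $Z_G(\Sigma,Y_L)$, the law of $y$ is rotation invariant. Hence $Y_{L,\delta}$ has mass $1-o(1)$ for each fixed $\delta>0$. By concentration, (4) remains true with $Y_{L,\delta}$ in place of $Y_L$.

Let $\Xi$ have rows $\xi^2,\dots,\xi^M$, and put $Z'=Z_\Xi(\Sigma,Y_{L,\delta})$. Lemma 7 gives, w.o.p.,
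$$N^{-1}\log Z'\ge f(m)-\beta m^2/2-h\varepsilon-C\delta.$$
Deleting the term containing $\xi^\mu$ changes the exponent in $Z'$ by at most $\sqrt\beta\,\delta N$. The resulting Gibbs measure is independent of $\xi^\mu$. By Hoeffding's inequality, the expected fraction of $Z'$ coming from $\max_{\mu\ge2}|m_\mu|>\varepsilon$ is at most
$$2M\exp(2\sqrt\beta\,\delta N-\varepsilon^2N/2).$$
For small $\delta$, this fraction is w.o.p. below $1/2$. Extending the integral to all $y\in\mathbb R^n$ gives $Z(B(m,\varepsilon))\ge\frac12e^{\beta N(m-\varepsilon)_+^2/2}Z'$. Choose $\varepsilon$ small, and then $\delta$ small. ∎

## 4. The upper bound

A *trial parameter* is a triple $\tau=(q,p,\zeta)$ with $q\in\mathcal Q$, $q\le p<1$ and $\zeta\in[\frac12,1]$. Put
$$\theta=1-\zeta,\qquad V=16/(1-p)^2,\qquad D_0=D(q)+\theta\beta(p-q),$$
and define
$$\begin{aligned}
U(h,v,w)&=\zeta^{-1}\mathbb E_z\log\mathbb E_{z'}\big(2\cosh(h+\sqrt vz+\sqrt wz')\big)^\zeta,\\
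\Pi(v,w)&=\tfrac v2(1-\theta p-\zeta q)+\tfrac w2(1-\theta p),\\
K_\tau&=\tfrac12\Big(\frac{\beta q}{D_0}-\log D(p)-\frac1\zeta\log\frac{D_0}{D(p)}\Big)\ge0.
\end{aligned}$$

### 4.1 Gaussian patterns

Let $g_0,g_1\in\mathbb R^N$ and $g_0',g_1'\in\mathbb R^n$ be independent standard Gaussian vectors. Let $\mathbb E_1$ integrate $(g_1,g_1')$ only. Define
$$P_\Sigma(v,w)=\frac1{\zeta N}\mathbb E\log\mathbb E_1\Big(\sum_{\sigma\in\Sigma}e^{(\sqrt vg_0+\sqrt wg_1)\cdot\sigma}\Big)^\zeta.$$

**Proposition 9.** Fix $L$ and $\tau$ with $\zeta<1$. Uniformly in nonempty $\Sigma$ and $n\le M$,
$$\frac1N\mathbb E\log Z_G(\Sigma,Y_L)\le\alpha K_\tau+\max_{[0,V]^2}(P_\Sigma-\Pi)+o(1).$$

*Proof.* For $t\in[0,1]$ and $s=(s_0,s_1)\in[0,\infty)^2$, consider the exponent
$$\sqrt{\tfrac{t\beta}N}\,y\cdot G\sigma+(s_0g_0+s_1g_1)\cdot\sigma+\sqrt{(1-t)\beta}\,(\sqrt q\,g_0'+\sqrt{p-q}\,g_1')\cdot y+\tfrac{(1-t)\beta(1-p)}2|y|^2.$$
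Let $\mathcal Z$ be its partition function on $\Sigma\times Y_L$, with reference measure $\gamma_n$ in $y$. Let $\langle\cdot\rangle$ be its Gibbs measure. Put
$$X=\frac1{\zeta N}\log\mathbb E_1\mathcal Z^\zeta,\qquad W=\frac{\mathcal Z^\zeta}{\mathbb E_1\mathcal Z^\zeta},\qquad\psi(t,s)=\mathbb EX-\Pi(s_0^2,s_1^2).$$

We use two laws for replicas $(\sigma^l,y^l)$.

- Under $\nu_1=\mathbb E[W\langle\cdot\rangle]$, all replicas share the same disorder.
- Under $\nu_0$, they share only $(G,g_0,g_0')$. Each replica independently draws its own $(g_1,g_1')$ with density $W$, and is then sampled from the corresponding Gibbs measure.

The two laws have the same one-replica marginal $\nu$. Write $R_{kl}=\sigma^k\cdot\sigma^l/N$, $Q_{kl}=y^k\cdot y^l/N$, $R=R_{12}$ and $Q=Q_{12}$. Put $r_0=\nu_0(R)-q$ and $r_1=\nu_1(R)-p$. Gaussian integration by parts gives
$$\partial_t\psi=-\frac\beta2\Big[\theta\,\nu_1\big((R-p)Q\big)+\zeta\,\nu_0\big((R-q)Q\big)\Big],\tag{5}$$
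$$\partial_{s_0}\psi=-s_0(\theta r_1+\zeta r_0),\qquad\partial_{s_1}\psi=-s_1\theta r_1.\tag{6}$$
In (5), the terms containing $Q_{11}$ cancel.

*Step 1: choosing $s$.* A probability vector $(a_\sigma)$ on $\Sigma$ satisfies $\sum a_\sigma^\zeta\le2^{\theta N}$. Together with the subadditivity of $x^\zeta$, this gives
$$\psi(t,s_0,s_1)\le\psi(t,s_0,0)+\theta\big(2\log2-(1-p)s_1^2/2\big).$$
From $g_0\cdot\sigma\le|g_0|_1$ we also get $\psi(t,s_0,0)\le\psi(t,0,0)+s_0-(1-p)s_0^2/2$. Hence $\psi(t,\cdot)$ attains its maximum on $[0,\sqrt V]^2$.

Fix $\eta\in(0,1)$ and put
$$\chi(t)=\max_{s}\{\psi(t,s)+\eta(s_0+s_1)\}.$$
The maximizers lie in a compact set depending only on $\tau$. From now on, $s$ is one of them. By (6), $s$ is an interior point, with $\theta r_1=\eta/s_1$ and $\theta r_1+\zeta r_0=\eta/s_0$. In particular $s_0,s_1\ge\eta$.

Jensen's inequality gives $\nu_1(Q)\ge\nu_0(Q)\ge0$. Therefore
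$$\theta r_1\nu_1(Q)+\zeta r_0\nu_0(Q)=\theta r_1\big(\nu_1(Q)-\nu_0(Q)\big)+(\theta r_1+\zeta r_0)\nu_0(Q)\ge0.\tag{7}$$
We next show that $R$ and $Q$ are asymptotically nonnegatively correlated under both laws. All errors are uniform in $t$, $\Sigma$ and $n$.

*Step 2: concentration.* Let $\Theta_j=g_j\cdot\sigma/N$ and $\bar\Theta_j=\nu(\Theta_j)=\partial_{s_j}\mathbb EX$. Let $s^u$ be $s$ with $s_j$ replaced by $s_j+u$, where $|u|\le\eta$. Maximality gives
$$\mathbb EX(s^u)-\mathbb EX(s)-u\bar\Theta_j\le u^2/2.$$
Concavity of $x^\zeta$ gives
$$\mathbb E_1W\langle e^{\zeta Nu\Theta_j}\rangle\le e^{\zeta N(X(s^u)-X(s))}.$$
The Gaussian Poincaré inequality gives $\operatorname{Var}X\le C/N$. Using both signs of $u$ and Jensen's inequality, we find, with $u=N^{-1/4}$,
$$\nu|\Theta_j-\bar\Theta_j|\le\frac{\log2}{\zeta Nu}+\frac u2+\frac C{u\sqrt N}=o(1).\tag{8}$$

*Step 3: two identities of Ghirlanda–Guerra type.* Put $\omega_1=\zeta$ and $\omega_0=0$. We claim that, for $j=0,1$ and for $(r,F)=(2,Q_{12})$ or $(3,Q_{23})$,
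$$\nu_j\Big(F\Big[\sum_{l=2}^rR_{1l}-(r-\omega_j)R_{1,r+1}\Big]\Big)=-(1-\omega_j)\,\nu_j(Q)\nu_j(R)+o(1).\tag{9}$$
For $j=1$, integration by parts shows that $s_1^{-1}\nu_1(F\Theta_1(\sigma^1))$ equals $\nu_1(F)$ plus the left side of (9). Since $\bar\Theta_1/s_1=1-\theta\nu_1(R)$, the claim follows from (8).

For $j=0$, let $l'$ denote a new replica drawn from the same Gibbs measure as replica $l$. In $\Theta_1(\sigma^1)$, use the copy of $g_1$ belonging to replica 1. Integration by parts gives
$$\nu_0\Big(F\Big[\frac{\Theta_0(\sigma^1)}{s_0}-\frac{\Theta_1(\sigma^1)}{s_1}\Big]\Big)=\nu_0\Big(F\Big[\sum_{l=2}^r(R_{1l}-\theta R_{1l'})-r\zeta R_{1,r+1}\Big]\Big).$$
By (8), the left side is $-\zeta\nu_0(F)\nu_0(R)+o(1)$. So it suffices to show that $\nu_0(F(R_{1l}-R_{1l'}))=o(1)$ for $2\le l\le r$.

Write $F=Q_{kl}$ with $k\ne l$. This quantity equals $N^{-2}\nu_0(\sigma^1\cdot\mathcal Cy^k)$, where
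$$\mathcal C=\mathbb E_1W\big(\langle\sigma y^{\mathsf T}\rangle-\langle\sigma\rangle\langle y\rangle^{\mathsf T}\big).$$
Let $e\in\mathbb R^N$ and $e'\in\mathbb R^n$ be unit vectors, and put $\mathcal S=e\cdot g_1-\zeta s_1\langle e\cdot\sigma\rangle$. Integration by parts in $g_1$ gives
$$s_1\,e\cdot\mathcal Ce'=\mathbb E_1[W\mathcal S\langle e'\cdot y\rangle],\qquad\mathbb E_1W\mathcal S^2=1-\zeta s_1^2\,\mathbb E_1W\operatorname{Var}_{\langle\cdot\rangle}(e\cdot\sigma)\le1.$$
By Cauchy–Schwarz, $\|\mathcal C\|_{\rm op}\le\sqrt{LN}/\eta$. The quantity is thus at most $L/(\eta\sqrt N)$ in absolute value, which proves (9).

*Step 4: conclusion.* Fix $j$. Let $x_1,x_2,x_3$ be the numbers $\nu_j(Q_{12}R_{12})$, $\nu_j(Q_{12}R_{13})$, $\nu_j(Q_{12}R_{34})$, each reduced by $\nu_j(Q)\nu_j(R)$.

The replicas are conditionally independent. Hence $x_1-2x_2+x_3$ is $N^{-2}$ times the mean squared Hilbert–Schmidt norm of the conditional covariance matrix of $\sigma$ and $y$. In particular it is nonnegative. By (9), $x_1=(2-\omega_j)x_2+o(1)$ and $2x_2=(3-\omega_j)x_3+o(1)$. Therefore
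$$0\le x_1-2x_2+x_3=\frac{1-\omega_j}{3-\omega_j}\,x_1+o(1).$$
So $\nu_j(RQ)\ge\nu_j(R)\nu_j(Q)-o(1)$. With (5) and (7), this gives $\partial_t\psi\le o(1)$ at $s$.

The function $\chi$ is Lipschitz, and $\chi'=\partial_t\psi$ at a maximizer for almost every $t$. Thus
$$N^{-1}\mathbb E\log Z_G(\Sigma,Y_L)=\psi(1,0,0)\le\chi(1)\le\chi(0)+o(1).$$
At $t=0$ the two species decouple. The spins contribute $P_\Sigma$. The hidden units contribute at most $nK_\tau/N$, as one sees by extending the integral to $\mathbb R^n$ and evaluating the Gaussian integrals. Let $N\to\infty$ and then $\eta\to0$. ∎

### 4.2 Binary patterns

For $I\subset\{1,\dots,M\}$ and $a\in\mathbb R^I$, put
$$\Sigma(I,a,\delta)=\{\sigma:\ m_\mu=a_\mu\ \text{for }\mu\in I,\ \ |m_\mu|\le\delta\ \text{for }\mu\notin I\}.$$
For $A\ge0$, with $e$ uniform on $\{\pm1\}^I$, define the continuous function
$$\Psi_{\tau,A}(a)=\frac{\beta|a|^2}2+\alpha K_\tau+\max_{(v,w)\in[0,V]^2}\ \min_{\lambda\in\mathbb R^I,\,|\lambda|\le A}\big\{\mathbb EU(\lambda\cdot e,v,w)-\lambda\cdot a-\Pi(v,w)\big\}.$$
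A scalar argument refers to the case $|I|=1$.

Two standard events hold w.o.p.

- The pattern matrix has squared operator norm at most $L_0N$, with $L_0=L_0(\alpha)$. Hence $\sum_\mu m_\mu(\sigma)^2\le L_0$ for all $\sigma$.
- For fixed $k$ and all $|I|\le k$, the empirical law of the vectors $(\xi^\mu_i)_{\mu\in I}$, $i\le N$, is within $N^{-1/4}$ of uniform. Hence the normalized Gram matrix of these patterns tends to the identity, and $\sum_{\mu\in I}m_\mu(\sigma)^2\le1+o(1)$ for all $\sigma$.

**Proposition 10.** There is $C_0=C_0(\alpha,\beta)$ with the following property. Fix $\tau,A,k$ and a small $\delta>0$. Then w.o.p., for all $1\le|I|\le k$ and all $a$,
$$N^{-1}\log Z(\Sigma(I,a,\delta))\le\Psi_{\tau,A}(a)+C_0\delta.$$

*Proof.* Since $\Psi_{\tau,A}$ is continuous in $\zeta$, uniformly in $a$, we may assume $\zeta<1$. There are only polynomially many pairs $(I,a)$ to consider, so we may fix one.

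Condition on the patterns in $I$. Let $\Sigma=\{m_\mu=a_\mu,\ \mu\in I\}$, which we may assume is nonempty. Let $\Xi$ be the matrix of the other patterns.

For $\sigma\in\Sigma(I,a,\delta)$, the measure $e^{\sqrt{\beta/N}\,y\cdot\Xi\sigma}\gamma_n(dy)$ is a multiple of the Gaussian with mean $\sqrt{\beta N}(m_\mu)_{\mu\notin I}$ and identity covariance. For large $N$, at least half its mass lies in $Y_{L,2\sqrt\beta\delta}$, where $L=2\beta L_0+4\alpha$. Hence
$$Z(\Sigma(I,a,\delta))\le2e^{\beta N|a|^2/2}Z_\Xi(\Sigma,Y_{L,2\sqrt\beta\delta}).$$
Apply Lemma 7 and Proposition 9. To bound $P_\Sigma$, use $1_\Sigma\le\exp(N\sum_{\mu\in I}\lambda_\mu(m_\mu-a_\mu))$, which gives
$$P_\Sigma(v,w)\le\frac1N\sum_iU\Big(\sum_{\mu\in I}\lambda_\mu\xi^\mu_i,v,w\Big)-\lambda\cdot a.$$
The average equals $\mathbb EU(\lambda\cdot e,v,w)+o(1)$, uniformly for $|\lambda|\le A$ and $(v,w)\in[0,V]^2$. ∎

**Lemma 11.** (i) $\Psi_{\tau,A}(a)\le\Psi_{\tau,A}(|a|)$.

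(ii) For $m\in[0,1]$ we have $\inf_{\tau,A}\Psi_{\tau,A}(m)\le f(m)$. The inequality is strict if $m<1$ and $\mathrm{AT}(m)>1$.

*Proof.* (i) The function $U(\cdot,v,w)$ is obtained from $\log2\cosh$ by running $u_t=\frac12(u_{xx}+cu_x^2)$, first with $c=\zeta$ and then with $c=0$. The bounded odd function $k=u_{xxx}$ satisfies
$$k_t=\tfrac12k_{xx}+cu_xk_x+3cu_{xx}k,$$
an equation with bounded coefficients. Initially $k\le0$ on $x\ge0$, and the maximum principle preserves this. So $U$ is even and is a concave function of $h^2$. Choose $\lambda$ parallel to $a$ and apply Jensen's inequality, using $\mathbb E(\lambda\cdot e)^2=|\lambda|^2$.

(ii) For $\zeta=1$ we have $K_\tau=K(q)$ and
$$U-\Pi=\mathbb E\log2\cosh(h+\sqrt vz)-v(1-q)/2.$$
If $m<1$, take the optimal $q$ and $A\ge h_m(V)$. Then $\Psi_{\tau,A}(m)=f(m)$. If $m=1$, let $A\to\infty$ and then $q=p\to1$.

Now suppose $\mathrm{AT}(m)>1$. Let $(h_*,v_*,q)$ be the optimizers, write $D=D(q)$, and put $\Gamma_*=\mathbb E\operatorname{sech}^4(h_*+\sqrt{v_*}z)$. Take $p=q+d$ with $d>0$ small, and $A=h_m(V)$. Define
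$$\Omega(\theta,v,w)=U(h_m(v),v,w)-h_m(v)m-\Pi(v,w).$$
Then $\Psi_{\tau,A}(m)\le\beta m^2/2+\alpha K_\tau+\max_{[0,V]^2}\Omega$, and the right side equals $f(m)$ at $\theta=0$. At $\theta=0$ the maximizers of $\Omega$ form the set $\{v_*\}\times[0,V]$. Both $\Omega$ and $\partial_\theta\Omega$ are continuous. By Danskin's theorem, the right derivative of $\max\Omega$ at $\theta=0$ is $\max_w\partial_\theta\Omega(0,v_*,w)$.

Let $dX_u=\tanh X_u\,du+dB_u$, where $B$ is a Brownian motion and $X_0=h_*+\sqrt{v_*}z$. Put $r(u)=\mathbb E\tanh^2X_u$. Itô's formula gives $r'(u)=\mathbb E\operatorname{sech}^4X_u>0$, with $r(0)=q$ and $r'(0)=\Gamma_*$.

The derivative $\partial_\zeta U$ at $\zeta=1$ is the mean relative entropy of the $\cosh$-tilted Gaussian with respect to the Gaussian. By Girsanov's theorem it equals $\frac12\int_0^wr(u)\,du$. Hence
$$\max_w\partial_\theta\Omega(0,v_*,w)=\frac{v_*d}2+\frac12\max_w\int_0^w(p-r(u))\,du=\frac{v_*d}2+\frac{d^2}{4\Gamma_*}+o(d^2).$$
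Direct differentiation gives
$$\alpha\,\partial_\theta K_\tau\big|_{\theta=0}=\frac\alpha2\Big[-\frac{\beta^2qd}{D^2}+\log\Big(1+\frac{\beta d}D\Big)-\frac{\beta d}D\Big]=-\frac{v_*d}2-\frac{b^2d^2}4+O(d^3).$$
The sum is $d^2(1-\mathrm{AT}(m))/(4\Gamma_*)+o(d^2)$, which is negative for small $d$. Fix such a $d$ and take $\theta>0$ small. ∎

## 5. Proofs of the theorems

**Proof of Theorem 1.** The set $B(m,\varepsilon)$ is a union of at most $N+1$ sets $\Sigma(\{1\},a,\varepsilon)$ with $|a-m|\le\varepsilon$. Proposition 10, Lemma 11(ii) and the continuity of $\Psi_{\tau,A}$ give the upper bounds in (a) and (b). Proposition 8 gives the lower bound in (a). ∎

In the next two proofs we assign to each $\sigma$ the set $I=\{1\}\cup\{\mu:|m_\mu(\sigma)|>\delta\}$ and the vector $a=(m_\mu(\sigma))_{\mu\in I}$. Then $\sigma\in\Sigma(I,a,\delta)$, and w.o.p. $|I|\le1+L_0/\delta^2$ for all $\sigma$. So only polynomially many pairs $(I,a)$ occur.

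**Proof of Theorem 2.** Let $F$ be any number such that $\inf_{\tau,A}\Psi_{\tau,A}(m)<F$ for all $m\in[0,1]$. By compactness, there are finitely many pairs $(\tau_j,A_j)$ and an $\eta>0$ such that $\min_j\Psi_{\tau_j,A_j}\le F-\eta$ on $[0,1+\eta]$.

Take $\delta$ small, with $C_0\delta<\eta/2$. Since $|a|\le1+o(1)$, Proposition 10 and Lemma 11(i) give $N^{-1}\log Z(\{\pm1\}^N)\le F-\eta/2$ w.o.p. Deterministically, $0\le\log Z(\{\pm1\}^N)\le CN^2$. Hence $\limsup F_N<F$.

By Lemma 11(ii), every $F>\max f$ qualifies. If no maximizer has $\mathrm{AT}\le1$, then $F=\max f$ also qualifies. If some maximizer has $\mathrm{AT}\le1$, Proposition 8 gives $\liminf F_N\ge\max f$. ∎

**Proof of Theorem 3.** By Lemma 6(iii), $f$ is analytic and nonconstant, so the local maximum is strict. Fix a compact interval in $(0,1)$, centered at $m^*$, on which $m^*$ is the only maximizer. On this interval the optimal $q$ ranges over a compact set $\mathcal K\subset\mathcal Q$. Let $d=\min_{\mathcal K}D>0$, and let $\varepsilon$ be smaller than the radius of the interval.

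Consider $a=(a_1,a')$ with $|a_1-m^*|\le\varepsilon$, $|a'|_\infty\le\varepsilon$ and $|a'|^2\le L_0$. Take $\tau=(q,q,1)$ with $q\in\mathcal K$. Given $v\le V$, choose
$$v'=v+\beta^2|a'|^2,\qquad\lambda=(h_{a_1}(v'),\ \beta a').$$
These vectors $\lambda$ are bounded by a constant $A$ that does not depend on $|I|$.

The sign $e_1$ may be set to $1$ by symmetry. Replace the other signs $e_\mu$ by Gaussians, one at a time. The third derivative of $\log\cosh$ is bounded, so this changes $\mathbb E\log2\cosh(\lambda\cdot e+\sqrt vz)$ by at most $C\sum_{\mu\ne1}|a_\mu|^3\le C\varepsilon|a'|^2$, where $C=C(\beta)$. The Gaussian field now has variance $v'$. Therefore
$$\Psi_{\tau,A}(a)\le\bar f(a_1,q)+\Big(\frac\beta2-\beta+\frac{\beta^2(1-q)}2+C\varepsilon\Big)|a'|^2\le\bar f(a_1,q)-\frac{\beta d}4|a'|^2,$$
once we fix $\varepsilon$ with $C\varepsilon\le\beta d/4$.

Let $\delta<\varepsilon'$. By continuity, there are finitely many $q_j\in\mathcal K$ with $\min_j\bar f(\cdot,q_j)\le f+\delta$ on the interval. Proposition 10 gives, w.o.p. for all the pairs $(I,a)$ under consideration,
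$$N^{-1}\log Z(\Sigma(I,a,\delta))\le f(a_1)-\frac{\beta d}4|a'|^2+(C_0+1)\delta.$$
If $\sigma\in B(m^*,\varepsilon)\setminus B(m^*,\varepsilon')$, then $|a_1-m^*|>\varepsilon'$ or $|a'|>\varepsilon'$. For small $\delta$, the right side is then at most $f(m^*)-3c$ for some $c>0$. Sum over $(I,a)$, and apply Proposition 8 to $B(m^*,\varepsilon')$ with $\eta=c$. ∎

## 6. Proofs of the corollaries

Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function. For $v>0$, write $s=\sqrt v$ and $x=h/s$. Let $\ell$ have density $\frac12\operatorname{sech}^2$. Then $\tanh u=\mathbb E\operatorname{sign}(u+\ell)$, $\mathbb E\ell^2=\pi^2/12$ and $\mathbb E\ell^4=7\pi^4/240<2.85$. The first two equations in (2) become
$$m=2\,\mathbb E\Phi(x+\ell/s)-1,\qquad1-q=\frac2s\,\mathbb E\varphi(x+\ell/s).\tag{10}$$
Since $b^2=v/q$, we also have
$$\mathrm{AT}(m)=\frac{s\varphi(x)}q\,\mathcal I,\qquad\mathcal I=\int_{\mathbb R}\operatorname{sech}^4(y)\cosh(hy/v)\,e^{-y^2/(2v)}\,dy.\tag{11}$$
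If $h\le v$, then $\mathcal I\le\int\operatorname{sech}^3=\pi/2$.

If $h\ge v$, then $\mathrm{AT}(m)\le1$ automatically, as in [18]. Indeed,
$$1-q\le\mathbb E\operatorname{sech}^2(v+\sqrt vz)\le\frac1{1+v}.$$
The first inequality is Anderson's. The middle term is the minimal mean square error for estimating a uniform sign $e$ from $\sqrt v\,e+z$, and the last is the error of the best linear estimator. Hence $\mathrm{AT}(m)\le v(1-q)/q\le1$.

**Proof of Corollary 4.** Take $x=2.14$ and $s=13.559$. Put $h_0=xs=29.01626$ and $v_0=s^2$, and define $m_0,q_0$ by (10). Then $h_0=h_{m_0}(v_0)$ and $q_0=q_{m_0}(v_0)$.

Both $2|\varphi'''|$ and $|\varphi''''|$ are at most $1.2$. Taylor's formula therefore gives
$$m_0=2\Phi(x)-1-\frac{\pi^2x\varphi(x)}{12s^2}+e_1,\qquad 1-q_0=\frac2s\Big[\varphi(x)\Big(1+\frac{\pi^2(x^2-1)}{24s^2}\Big)+e_2\Big],$$
with $|e_1|,|e_2|\le1.2\cdot2.85/(24s^4)<5\cdot10^{-6}$. The standard values $\Phi(2.14)>0.98382$ and $0.04040<\varphi(2.14)<0.04041$ yield
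$$m_0>0.96724,\qquad0.00600<1-q_0<0.00601.$$
With $\beta=30$, it follows that $\beta m_0>29.017>h_0$ and
$$\alpha_{m_0}(v_0)>\frac{13.559^2\cdot0.8197^2}{900\cdot0.994}>0.13808>\alpha.$$
By Lemma 6, the optimizers at $m_0$ satisfy $v<v_0$ and $h\le h_0$. Thus $f'(m_0)>0$. Since $f'<0$ near $1$, there is a local maximum $m^*\in(m_0,1)$.

It remains to check the AT condition at $m^*$. Let $h,v,q,s,x$ now refer to $m^*$, so that $h=30m^*$. We may assume $h\le v$. The function $\operatorname{sign}-\tanh$ is odd and nonnegative on $[0,\infty)$, so $2\Phi(x)-1\ge m^*>0.967$. Since $\Phi(2.13)<0.9835$, we get $x>2.13$ and $\varphi(x)<0.0413$. Using $s=30m^*/x$ and $q\ge(m^*)^2$ in (11),
$$\mathrm{AT}(m^*)\le\frac\pi2\cdot\frac{30\,\varphi(x)}{x\,m^*}\le\frac\pi2\cdot\frac{30\cdot0.0413}{2.13\cdot0.967}<0.95.\qquad∎$$

**Proof of Corollary 5.** All limits below are as $\alpha\to0$, uniformly in $\beta\ge2$ and in the choice of a maximizer $m$ of $f$. At a maximizer, $h=\beta m$.

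Put $u=\sqrt v/\beta$ and $D=D(q)$. We have $q\ge\frac12$, $uD=\sqrt{\alpha q}$ and, by (10), $u(1-D)\le1$. Hence $u\le2$ and $D\ge\sqrt\alpha/3$. Substitution in (1) gives
$$\frac{f(m)}\beta=J_\beta(m,u)+O(\sqrt\alpha),\qquad J_\beta(m,u)=\frac1\beta\mathbb E\log2\cosh\big(\beta(m+uz)\big)-\frac{m^2+u^2}2.$$
Let $m_\beta>0.95$ solve $m_\beta=\tanh(\beta m_\beta)$, and put $m_\infty=1$. By (3), $f(m)/\beta\ge J_\beta(m_\beta,0)$.

The function $J_\beta(m,u)$ extends continuously to $\beta\in[2,\infty]$. For each such $\beta$, strict concavity in the squared field gives $J_\beta(m,u)<J_\beta(\sqrt{m^2+u^2},0)$ when $u>0$. So its only maximizer on $[0,1]\times[0,2]$ is $(m_\beta,0)$. By compactness, $u\to0$ and $m-m_\beta\to0$.

If $h\ge v$, then $\mathrm{AT}(m)\le1$. Since $v\ge\alpha\beta^2/2$, this case requires $\beta\le2/\alpha<\beta_*$.

If $h<v$, then $\beta>m/u^2$. By (10) and the exponential tail of $\ell$, both $1-m$ and $1-D$ are $O(e^{-c/u^2})$. Since $u^2=\alpha q/D^2$, it follows that $u^2=\alpha(1+O(e^{-c'/\alpha}))$ and $x^2=1/\alpha+o(1)$. Then (11) gives
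$$\mathrm{AT}(m)=(1+o(1))\,\frac\beta{\beta_*}\cdot\frac{3\mathcal I}4.$$
For $\beta\le\beta_*/2$ this is less than $1$, because $\mathcal I\le\pi/2$. For $\beta\ge\beta_*/2$ we have $v\to\infty$ and $h/v\to0$, so $\mathcal I\to\int\operatorname{sech}^4=4/3$. Theorem 2 completes the proof. ∎

## References

1. D. J. Amit, H. Gutfreund, H. Sompolinsky. Storing infinite numbers of patterns in a spin-glass model of neural networks. *Phys. Rev. Lett.* 55 (1985). Statistical mechanics of neural networks near saturation. *Ann. Phys.* 173 (1987).
2. J.-P. Naef, A. Canning. Reentrant spin glass behaviour in the replica symmetric solution of the Hopfield neural network model. *J. Phys. I France* 2 (1992).
3. M. Talagrand. Rigorous results for the Hopfield model with many patterns. *Probab. Theory Relat. Fields* 110 (1998).
4. A. Bovier, V. Gayrard. The retrieval phase of the Hopfield model: a rigorous analysis of the overlap distribution. *Probab. Theory Relat. Fields* 107 (1997).
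5. M. Talagrand. *Mean Field Models for Spin Glasses*, Vols. I–II. Springer, 2011.
6. A. Ali, J. Boursier, H.-B. Chen, F.-H. Ho, V. Issa, J.-C. Mourrat. Free energy of the Hopfield model. arXiv:2611.03306.
7. F. Camilli, P. Contucci, E. Mingione. The solution of the Hopfield model with Gaussian patterns. arXiv:2610.32618.
8. C. M. Newman. Memory capacity in neural network models: rigorous lower bounds. *Neural Networks* 1 (1988).
9. J. Feng, M. Shcherbina, B. Tirozzi. On the critical capacity of the Hopfield model. *Comm. Math. Phys.* 216 (2001).
10. M. Stojnic. Capacity of the Hebbian-Hopfield network associative memory. arXiv preprint, 2024.
11. H. Kim. On the de Almeida–Thouless transition surface in the multi-species SK model with centered Gaussian external field. arXiv preprint, 2025.
12. A. Barra, G. Genovese, F. Guerra, D. Tantari. How glassy are neural networks? *J. Stat. Mech.* (2012).
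13. E. Bates, Y. Sohn. Balanced multi-species spin glasses. arXiv preprint, 2025.
14. J.-C. Mourrat. Nonconvex interactions in mean-field spin glass models. *Probab. Math. Phys.* 2 (2021).
15. F. L. Toninelli. About the Almeida–Thouless transition line in the Sherrington–Kirkpatrick mean-field spin glass model. *Europhys. Lett.* 60 (2002).
16. F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. *Comm. Math. Phys.* 233 (2003).
17. M. Aizenman, J. L. Lebowitz, D. Ruelle. Some rigorous results on the Sherrington–Kirkpatrick spin glass model. *Comm. Math. Phys.* 112 (1987).
18. P. Lopatto. Replica symmetry up to the de Almeida–Thouless line in the Sherrington–Kirkpatrick model. arXiv:2604.11921.
19. M. Talagrand. Free energy of the spherical mean field model. *Probab. Theory Relat. Fields* 134 (2006). The formula is due to Kosterlitz, Thouless and Jones, *Phys. Rev. Lett.* 36 (1976).
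20. J. Boursier, J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350.
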